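\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmstar}{Theorem}
\newtheorem*{corstar}{Corollary}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{Rk}[thm]{Remark}
\newenvironment{pf}{\begin{proof}[\normalfont\bfseries Proof]}{\end{proof}}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
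\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\rk}{rk}

\title{A Superlinear Lower Bound for the Number of Hida Families\\ of Tame Level One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Ord(p)$ be the number of systems of Hecke eigenvalues modulo $p$ that arise from $p$-ordinary cusp forms of level one and weight at most $p+1$. A conjecture of Khare and Centeleghe implies that $\Ord(p)\sim p^2/48$. We prove that $\Ord(p)\geq p^{8/7-\eps}$ for every sufficiently large prime $p$. The same bound follows for the number of pairwise non-congruent Hida families of tame level one, and for the $p$-rank of the Igusa curve. The proof estimates the rank modulo $p$ of a matrix of Hurwitz class numbers by means of its singular values.
\end{abstract}

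\section*{Introduction}

\subsection*{The setup}

Let $p\geq5$ be a prime number, and fix a prime $\mathfrak p$ of $\overline{\Z}$ above $p$. Write $S_k$ for the space of cusp forms of weight $k$ for $\SL_2(\Z)$. A normalised eigenform $f=\sum a_n(f)q^n\in S_k$ is \emph{ordinary} if $a_p(f)\not\equiv0\pmod{\mathfrak p}$. Its \emph{residual eigensystem} is the sequence $(a_\ell(f)\bmod\mathfrak p)$, indexed by the primes $\ell\neq p$. Let $\Ord(p,k)$ be the number of distinct residual eigensystems of ordinary eigenforms in $S_k$. By Hida theory \cite{Hida}, for $k\geq4$ this number depends only on $k$ modulo $p-1$. We study
\[\Ord(p):=\sum_{\substack{4\leq k\leq p+1\\ k\text{ even}}}\Ord(p,k),\]
which counts the cuspidal Hida families of tame level one up to congruence.

The dimension formula gives $\Ord(p)\leq p^2/48+O(p)$, and this should be the truth. Indeed, Khare \cite[\S8]{Khare} asked whether the number of odd irreducible two-dimensional mod $p$ representations of $G_\Q$ unramified outside $p$ is asymptotic to $p^3/48$, and Centeleghe conjectured that it is. Since a non-ordinary eigensystem of weight $k$ has a twist of weight $p+3-k$, their conjecture implies that $\Ord(p)\sim p^2/48$ (see \cite[\S3]{Centeleghe}). The computations of Gouv\^ea \cite{Gouvea}, Centeleghe \cite{Centeleghe}, and Citro and Ghitza \cite{CG} support this: non-ordinary forms of weight at most $p+1$ are very rare.

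Lower bounds are much weaker. The twist just mentioned shows that every eigenform of weight $k$ is ordinary when $S_{p+3-k}=0$. This provides about $p/2$ ordinary eigenforms, but they lie in six weights, and the argument does not prevent those of a given weight from all being congruent. Dihedral representations provide $p^{1/2+o(1)}$ ordinary eigensystems when $p\equiv3\pmod 4$, and Eisenstein congruences provide one for each irregular index. An argument of Serre \cite[\S8]{Khare} gives $\gg p$ eigensystems up to twist, with no information on $a_p$. We know of no published lower bound for $\Ord(p)$ that grows faster than linearly, even if eigenforms are counted in place of eigensystems.

\subsection*{Statement of results}

Our main result gains a power of $p$, and has no exceptional set of primes.

\begin{thmstar}[Theorem \ref{main}]
Let $\eps>0$. For every sufficiently large prime $p$, there are at least $p^{1-\eps}$ even weights $k\leq p+1$ such that $\Ord(p,k)\geq p^{1/7-\eps}$. Moreover,
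\[\Ord(p)\geq p^{8/7-\eps}.\]
\end{thmstar}

This falls well short of the conjectured exponent $2$, and our method does not go beyond $8/7$ (see Remark \ref{limit}). The theorem has the following consequences.

\begin{corstar}[Corollaries \ref{hida} and \ref{galois}]
Let $\eps>0$. For every sufficiently large prime $p$, the following hold.
\begin{enumerate}
\item There are at least $p^{8/7-\eps}$ pairwise non-congruent cuspidal Hida families of tame level one.
\item The Igusa curve of level $p$ has $p$-rank at least $p^{8/7-\eps}$.
\item There are at least $p^{15/7-\eps}$ isomorphism classes of continuous odd representations $G_\Q\to\GL_2(\overline{\F}_p)$ that are unramified outside $p$, are reducible on a decomposition group at $p$, and whose image contains a conjugate of $\SL_2(\F_p)$.
\end{enumerate}
\end{corstar}

Let us describe the proof. Let $m$ and $m'$ run through primes of size $M$. Modulo $p$, the matrix of the traces of $T_pT_mT_{m'}$ on $S_k$ has rank at most $\Ord(p,k)$. By the trace formula, these matrices are, up to terms of rank one, the diagonal blocks of the reduction of a single matrix whose entries are the class numbers $H(4pmm'-t^2)$. If ordinary eigensystems were scarce, the large minors of this matrix would be divisible by a high power of $p$. It therefore suffices to find a large minor that is non-zero and small. Comparing the size of a determinant with its divisibility by $p$ is a classical device: it bounds the index of irregularity through Maillet's determinant \cite{Carlitz}. In the same spirit, Centeleghe \cite{Centeleghe} bounds the number of eigensystems from below in terms of the $p$-adic valuation of a discriminant.

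Two estimates are needed. For the size of the minors, we expand the class numbers in Kloosterman sums, following Zagier \cite{Zagier} and Soundararajan and Young \cite{SY}. Truncating this expansion gives good approximations of low rank, so that the singular values decay.

Non-vanishing is the more delicate point. The bilinear form $\mathrm{Tr}(T_pxy)$ has no positivity, and the trace formula for $T_{pmm'}$ has no identity term that could make the diagonal dominant. We show instead that the matrix still correlates with an explicit matrix of Legendre symbols after its low rank part has been projected away. A fourth moment estimate for character sums shows that no matrix of small rank can correlate so well.

\subsection*{Organisation of the paper}

Section \ref{sec_back} recalls the facts on class numbers and exponential sums that we use. Section \ref{sec_prelim} introduces the matrix of class numbers and relates its rank modulo $p$ to ordinary eigensystems. We approximate it by matrices of low rank in section \ref{sec_approx}, and bound its rank over $\C$ from below in section \ref{sec_rank}. The main theorem is proved in section \ref{sec_main}, and its consequences in section \ref{sec_app}.

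\subsection*{General notations}

We write $e(x)=e^{2i\pi x}$, $x_+=\max(x,0)$, and $\tau$ for the divisor function. The Kloosterman sum is $S(a,b;c)=\sum_{y\in(\Z/c\Z)^\times}e((ay+by^{-1})/c)$. In estimates, $\eps$ is an arbitrarily small positive number that may change from line to line. Implied constants may depend on $\eps$ and on the parameter $\eta$ fixed in section \ref{sec_prelim}.

For a complex matrix $B$, we denote its singular values by $s_1(B)\geq s_2(B)\geq\cdots$, and we put $\|B\|_r=(\sum_js_j(B)^r)^{1/r}$. Thus $\|\cdot\|_2$ is the norm attached to the inner product $\langle B,B'\rangle=\sum_{i,j}B_{ij}\overline{B'_{ij}}$. The standard inequalities on singular values used below are in \cite[Chapter 3]{HJ}.

\section{Background on class numbers and exponential sums}\label{sec_back}

\subsection{Hurwitz class numbers}

For $D>0$ congruent to $0$ or $3$ modulo $4$, let $H(D)\in\frac16\Z$ be the Hurwitz class number. We put $H(D)=0$ for $D<0$. Both of the following propositions can be found in \cite{Zagier}.

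\begin{prop}[Eichler--Selberg]\label{ES}
Let $k\geq4$ be even and let $N\geq1$ be a non-square. Then
\[\mathrm{Tr}(T_N\mid S_k)=-\frac12\sum_{t\in\Z}P_k(t,N)H(4N-t^2)-\frac12\sum_{dd'=N}\min(d,d')^{k-1},\]
where $P_k(t,N)$ is the coefficient of $x^{k-2}$ in $(1-tx+Nx^2)^{-1}$.
\end{prop}

For an integer $\delta$, let $\rho_c(\delta)$ be the number of $x$ modulo $2c$ with $x^2\equiv\delta\pmod{4c}$.

\begin{prop}[{\cite[Proposition 3]{Zagier}}]\label{Zag}
Let $\delta=\delta_0f^2<0$, where $\delta_0$ is a fundamental discriminant. Then
\[L(s,\delta):=\frac{\zeta(2s)}{\zeta(s)}\sum_{c\geq1}\frac{\rho_c(\delta)}{c^s}=L(s,\chi_{\delta_0})\sum_{d\mid f}\frac{\mu(d)\chi_{\delta_0}(d)}{d^{s}}\sum_{a\mid f/d}a^{1-2s},\]
and $H(-\delta)=\pi^{-1}\sqrt{-\delta}\,L(1,\delta)$.
\end{prop}

For integers $N$ and $t$, define
\[\kappa_c=\kappa_c(N,t):=\sum_{d\mid c}\mu(c/d)\rho_d(t^2-4N).\]
When $t^2<4N$, we thus have $\sum_c\kappa_cc^{-s}=L(s,t^2-4N)/\zeta(2s)$. The case $N=1$ of the next lemma is contained in \cite[Lemma 2.3]{SY}.

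\begin{lm}\label{kappa}
We have
\[\kappa_c(N,t)=\frac1c\sum_{x\bmod c}S(x^2,N;c)\,e\!\left(\frac{xt}c\right).\]
The number $\kappa_c$ is multiplicative in $c$, depends only on $N$ and $t$ modulo $c$, and satisfies $|\kappa_c|\leq c$. If $\gcd(c,N)=1$, its mean value over $t$ is $\mu(c)/c$. For an odd prime $\ell$, we have $\kappa_\ell=\left(\frac{t^2-4N}{\ell}\right)$.
\end{lm}

\begin{pf}
The substitution $x=2y-t$ shows that $\rho_c(t^2-4N)$ is the number of pairs $(y,z)$ modulo $c$ with $y+z\equiv t$ and $yz\equiv N$. This gives the multiplicativity and the value of $\kappa_\ell$. It also gives $\rho_c(t^2-4N)=c^{-1}\sum_{x\bmod c}K(x)e(-xt/c)$, where, with all variables taken modulo $c$,
\[K(x)=\sum_{yz\equiv N}e\!\left(\frac{xy+xz}c\right)=\frac1c\sum_{y,z,v}e\!\left(\frac{xy+xz+Nv-yzv}c\right)=\sum_{yv\equiv x}e\!\left(\frac{xy+Nv}c\right).\]
Group the terms of the last sum according to $d=\gcd(v,c)$, which must divide $x$. If $v=dv'$, then $y$ takes the $d$ values congruent to $(x/d)v'^{-1}$ modulo $c/d$. Hence
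\[K(x)=\sum_{d\mid\gcd(x,c)}d\,S\big((x/d)^2,N;c/d\big).\]
Substituting, we get
\[\rho_c(t^2-4N)=\sum_{c'\mid c}\frac1{c'}\sum_{x\bmod c'}S(x^2,N;c')e(-xt/c').\]
The formula follows by M\"obius inversion and the change of variable $x\mapsto-x$. The remaining assertions follow from it, since $S(0,N;c)=\mu(c)$ when $\gcd(c,N)=1$.
\end{pf}

\subsection{Estimates for exponential and character sums}

\begin{prop}\label{tools}
Let $Q\geq1$, and let $I$ be a real interval of length $|I|$.
\begin{enumerate}
\item (Weil) We have $|S(a,b;c)|\leq\tau(c)\gcd(a,b,c)^{1/2}c^{1/2}$.
\item (Large sieve) Consider the matrix $(e(\alpha t))$, where $\alpha$ runs through the elements of $\Q/\Z$ of denominator at most $Q$, and the matrix $(\psi(t))$, where $\psi$ runs through the primitive characters of conductor at most $Q$. In both, $t$ runs through $I\cap\Z$. Their operator norms are $\ll(|I|+Q^2)^{1/2}$.
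\item (Burgess) For $\chi$ primitive of conductor $q>1$ and $\mathrm{Re}(s)=1/2$, we have $L(s,\chi)\ll|s|\,q^{3/16+\eps}$.
\item (Fourth moment) For every modulus $q$ and every $X\geq1$, we have
\[\sum_{\substack{\chi\bmod q\\ \chi\neq\chi_0}}\Big|\sum_{1\leq t\leq X}\chi(t)\Big|^4\ll q^{1+\eps}X^2.\]
\end{enumerate}
\end{prop}

For the first three statements see \cite[Chapters 11, 7 and 12]{IK} respectively. For the last one see \cite{CS}.

\section{Preliminary results on matrices of class numbers}\label{sec_prelim}

\subsection{Kernels and their matrices}

Fix $0<\eta<1/100$. From now on $p$ is large in terms of $\eta$. We put
\[M=p^{1/7-3\eta},\qquad X=6M\sqrt p.\]
Let $\cM$ and $\cM'$ be the sets of primes in $(M,2M]$ and $(2M,4M]$ respectively, and let $\cT=\Z\cap[1,X]$. Given $(m,m')\in\cM\times\cM'$, we always write $N=pmm'$ and $\kappa_c=\kappa_c(N,t)$. We have
\begin{equation}\label{sizes}
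\tfrac29X^2<4N<X^2,\qquad mm'<p,\qquad M^4\leq X<p/2.
\end{equation}
In particular, $\cT$ embeds in the group $U=\F_p^\times/\{\pm1\}$, whose order is $\gamma=(p-1)/2$.

\begin{df}
A \emph{kernel} is a function $g:\cM\times\cM'\times\cT\to\C$. We extend it by zero to $\cM\times\cM'\times U$. Its matrix $[g]$ has rows indexed by $\cM\times U$, columns indexed by $\cM'\times U$, and entries
\[[g]_{(m,u),(m',u')}=g(m,m',uu').\]
\end{df}

For two kernels $g$ and $g'$, we have
\begin{equation}\label{inner}
\langle[g],[g']\rangle=\gamma\sum_{m,m',t}g(m,m',t)\overline{g'(m,m',t)}.
\end{equation}
For a character $\chi$ of $U$, let $g_\chi$ be the matrix $\big(\sum_{t\in\cT}g(m,m',t)\chi(t)\big)_{m,m'}$. For two characters $\chi$ and $\chi'$, orthogonality gives
\begin{equation}\label{blocks}
\sum_{u,u'\in U}\chi(u)\chi'(u')g(m,m',uu')=\begin{cases}\gamma\,g_\chi(m,m')&\text{if }\chi=\chi',\\0&\text{otherwise.}\end{cases}
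\end{equation}
The matrix $\gamma^{-1/2}(\chi(u))_{\chi,u}$ is unitary. Hence the non-zero singular values of $[g]$ are those of all the blocks $g_\chi$ taken together.

\subsection{The rank modulo \texorpdfstring{$p$}{p}}

The kernel of interest is
\[h(m,m',t):=H(4pmm'-t^2).\]
As $N$ is not a square, $[6h]$ has integer entries. The reduction modulo $p$ of the trace formula used below is classical (see \cite{Koike}).

\begin{prop}\label{modp}
The rank $R_p$ of $[6h]$ modulo $p$ satisfies
\[R_p\leq\gamma+\sum_{\substack{4\leq k\leq p+1\\k\text{ even}}}\min\big(\Ord(p,k),p^{1/7}\big).\]
\end{prop}

\begin{pf}
The $\gamma$ characters of $U$ with values in $\F_p^\times$ are the maps $u\mapsto u^{k-2}$, for even $k$ with $4\leq k\leq p+1$. Identity \eqref{blocks} holds for them as well, and $p\nmid\gamma$. So $R_p$ is the sum over $k$ of the ranks modulo $p$ of the matrices
\[h_k=\Big(\sum_{t\in\cT}H(4pmm'-t^2)\,t^{k-2}\Big)_{m,m'}.\]
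Apply Proposition \ref{ES} with $N=pmm'$. We have $P_k(t,N)\equiv t^{k-2}\pmod p$, which is even in $t$ and vanishes at $t=0$. Since $mm'<p$, the smaller factor in a factorisation $N=dd'$ is the one prime to $p$. As $p$, $m$ and $m'$ are distinct primes, we obtain
\[-h_k(m,m')\equiv(1+m^{k-1})(1+m'^{\,k-1})+\sum_fa_p(f)a_m(f)a_{m'}(f)\pmod{\mathfrak p},\]
where $f$ runs through the normalised eigenforms in $S_k$. The non-ordinary forms contribute zero. The ordinary forms with a given residual eigensystem together contribute a matrix of rank at most one. Thus $h_k$ has rank at most $1+\Ord(p,k)$ modulo $p$. Its rank is also at most $\#\cM\leq p^{1/7}$.
\end{pf}

We will bound $R_p$ from below with the following lemma.

\begin{lm}\label{minor}
Let $B$ be an integer matrix, of rank $r$ over $\Q$ and of rank $r_p$ modulo $p$. Then $p^{r-r_p}\leq s_1(B)\cdots s_r(B)$.
\end{lm}

\begin{pf}
Choose a non-singular $r\times r$ submatrix. Its rank modulo $p$ is at most $r_p$, so its determinant is a non-zero multiple of $p^{r-r_p}$. This determinant is an entry of $\bigwedge^rB$, whose operator norm is $s_1(B)\cdots s_r(B)$.
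\end{pf}

\section{Approximations of low rank}\label{sec_approx}

All the estimates of this section hold uniformly for $(m,m')\in\cM\times\cM'$.

\subsection{Truncating the class number formula}

\begin{lm}\label{dyadic}
Let $1\leq Q\leq X$, let $I$ be an interval, and let $a_c$ be complex numbers with $|a_c|\leq1$. Then
\[\sum_{t\in I\cap\Z}\Big|\sum_{Q\leq c<2Q}a_c\frac{\kappa_c}c\Big|^2\ll p^\eps\left(\frac{|I|}Q+Q\right).\]
\end{lm}

\begin{pf}
Expand $\kappa_c$ by Lemma \ref{kappa} and put each fraction $x/c$ in lowest terms. The inner sum becomes $\sum b_{x'/c'}\,e(x't/c')$, over reduced fractions with $c'<2Q$, where
\[b_{x'/c'}=\sum_{d\,:\,Q\leq c'd<2Q}a_{c'd}\frac{S(d^2x'^2,N;c'd)}{(c'd)^2}.\]
We have $\gcd(N,c'd)\leq\gcd(N,c')\gcd(N,d)$, and $\sum_{d\leq y}\gcd(N,d)\leq\tau(N)y=8y$ for every $y>0$. Weil's bound therefore gives
\[b_{x'/c'}\ll p^\eps Q^{-3/2}\gcd(N,c')^{1/2}\frac Q{c'}.\]
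It follows that
\[\sum|b_{x'/c'}|^2\ll\frac{p^\eps}Q\sum_{c'<2Q}\frac{\gcd(N,c')}{c'}\ll\frac{p^\eps}Q.\]
The large sieve concludes the proof.
\end{pf}

Put $w(m,m',t)=\frac\pi6\sqrt{(4pmm'-t^2)_+}$, a formula that also makes sense for real $m\in[M,2M]$. As a function of $t\in\cT$, it is non-negative, non-increasing and at most $X$. For $Y\geq1$, define the kernel
\[F_Y:=w\sum_{c\leq Y}\frac{\kappa_c}c.\]

\begin{prop}\label{trunc}
For $1\leq Y\leq\sqrt M$, we have $\displaystyle\sum_{t\in\cT}|h-F_Y|^2\ll p^\eps X^3/Y$.
\end{prop}

\begin{pf}
Both kernels vanish when $t^2>4N$, so assume $t^2<4N$. By \eqref{sizes}, we have $Y^8\leq X$. Put $V=X/Y$, so that $V\geq2Y$. Fix a smooth function $\omega:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Its Mellin transform $\widetilde\omega$ decays rapidly in vertical strips, and its only pole is a simple one at $0$, with residue $1$. We have
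\[\sum_c\frac{\kappa_c}c\,\omega(c/V)=\frac1{2i\pi}\int_{\mathrm{Re}(s)=2}\frac{L(1+s,t^2-4N)}{\zeta(2+2s)}\,\widetilde\omega(s)V^s\,ds.\]
Move the contour to $\mathrm{Re}(s)=-1/2$. On that line $1/\zeta(2+2s)\ll\log(2+|s|)$, and the finite sum in Proposition \ref{Zag} is $\ll p^\eps$. Since $4N-t^2<X^2$, Burgess' bound shows that the right-hand side equals
\[\frac6{\pi^2}L(1,t^2-4N)+O\big(p^\eps X^{3/8}V^{-1/2}\big).\]
Multiplying by $w$ and using Proposition \ref{Zag}, we get
\[h-F_Y=w\sum_{Y<c\leq V}\frac{\kappa_c}c\,\omega(c/V)+O\big(p^\eps X^{11/8}V^{-1/2}\big).\]
The sum over $t$ of the square of the error term is $\ll p^\eps X^{11/4}Y\leq p^\eps X^3/Y$.

Split the sum over $c$ into $O(\log p)$ blocks $Q\leq c<2Q$ with $Y\leq Q\leq V$. By Lemma \ref{dyadic}, the sum of squares attached to each block is $\ll p^\eps X^2(X/Q+Q)\ll p^\eps X^3/Y$. The triangle inequality gives the result.
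\end{pf}

\subsection{Freezing the weight}

The factor $\kappa_c$ is periodic in $m$. To obtain a kernel of low rank, it remains to make $w$ piecewise constant in $m$. The larger $c$ is, the fewer pieces we can afford, but also the fewer we need.

Let $1\leq Y\leq\sqrt M$. For each power of two $Q\leq Y$, including $Q=1$, cut $(M,2M]$ into $K_Q=\lceil\sqrt{Y/Q}\,\rceil$ half-open intervals of equal length. For $m\in\cM$ and $Q\leq c<2Q$, let $m_c$ be the left endpoint of the interval containing $m$. Define
\[w_c(m,m',t):=w(m_c,m',t),\qquad A_Y:=\sum_{c\leq Y}w_c\frac{\kappa_c}c.\]

\begin{prop}\label{lowrank}
Let $1\leq Y\leq\sqrt M$.
\begin{enumerate}
\item There is a subspace $\cV_Y\subseteq\C^{\cM}$ of dimension $\ll Y^2$ such that the columns of $[A_Y]$ lie in $\cV_Y\otimes\C^U$. In particular, $\rk[A_Y]\ll pY^2$.
\item We have $\|[h-A_Y]\|_2^2\ll p^{1+\eps}M^2X^3/Y$.
\end{enumerate}
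\end{prop}

\begin{pf}
For fixed $m'$, $t$ and $c$, the number $w_c\kappa_c$ depends only on $m_c$ and on the class of $m$ modulo $c$. The functions of $m$ with this property form a space of dimension at most $cK_Q$. Let $\cV_Y$ be the sum of these spaces for $c\leq Y$. Its dimension is
\[\ll\sum_QQ^2K_Q\ll Y^{1/2}\sum_QQ^{3/2}\ll Y^2,\]
and it contains every function $A_Y(\cdot,m',t)$. This proves the first assertion.

For the second one, by \eqref{inner} and Proposition \ref{trunc}, it suffices to show that for each $(m,m')$ and each $Q$,
\begin{equation}\label{freeze}
\sum_{t\in\cT}(w-w_Q)^2\,\Big|\sum_{\substack{Q\leq c<2Q\\c\leq Y}}\frac{\kappa_c}c\Big|^2\ll\frac{p^\eps X^3}Y.
\end{equation}
Write $K=K_Q$, $x=4pmm'-t^2$ and $y=4pm_Qm'-t^2$. Then $0\leq x-y\leq X^2/K$. If $x\leq0$, both weights vanish. If $x>0$, we have
\[\big(\sqrt x-\sqrt{y_+}\big)^2\leq\min\left(x-y,\frac{(x-y)^2}x\right).\]
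The $t\in\cT$ with $x>0$ are covered by the intervals
\[I_j=\{t>0:(j-1)X/K<2\sqrt N-t\leq jX/K\},\qquad1\leq j\leq K.\]
On $I_j$ we have $x\gg(j-1)X^2/K$ by \eqref{sizes}, and hence $(w-w_Q)^2\ll X^2/(Kj)$. We apply Lemma \ref{dyadic} on each $I_j$, noting that $KQ^2\leq2Y^2\ll X$. The left-hand side of \eqref{freeze} is then
\[\ll p^\eps\sum_{j=1}^K\frac{X^2}{Kj}\cdot\frac X{KQ}\ll\frac{p^\eps X^3}{K^2Q}\leq\frac{p^\eps X^3}Y.\qedhere\]
\end{pf}

\section{The rank in characteristic zero}\label{sec_rank}

In this section we use the three parameters
\[Z=\sqrt M,\qquad\Lambda=Zp^{-\eta},\qquad Y=Zp^{-2\eta}.\]
They satisfy $p^\eta<Y<\Lambda$ and $2\Lambda\leq Z$.

\subsection{A test kernel}

Let $\cL$ be the set of primes in $(\Lambda,2\Lambda]$. None of them divides $2N$. For $\ell\in\cL$ and $a\in\F_\ell^\times$, expand in multiplicative characters:
\[\left(\frac{1-a}\ell\right)=\sum_{\psi\bmod\ell}j_\psi\psi(a),\qquad j_\psi=\frac1{\ell-1}\sum_{b\in\F_\ell^\times}\overline\psi(b)\left(\frac{1-b}\ell\right).\]
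By the evaluation of Jacobi sums, $|j_\psi|=1/(\ell-1)$ if $\psi^2=1$, and $|j_\psi|=\sqrt\ell/(\ell-1)$ otherwise. Let $\Psi_\ell$ be the set of characters modulo $\ell$ with $\psi^2\neq1$, and let $\Psi$ be the union of the $\Psi_\ell$ for $\ell\in\cL$. Define the kernels
\[\Phi_\ell(m,m',t):=\sum_{\psi\in\Psi_\ell}j_\psi\,\psi(4pmm')\,\overline\psi(t)^2,\qquad\Phi:=\sum_{\ell\in\cL}\Phi_\ell.\]
As a function of $t\in\Z$, $\Phi_\ell$ is real, has period $\ell$ and has mean value zero. It vanishes when $\ell\mid t$. When $\ell\nmid t$, taking $a=4N/t^2$ shows that $\Phi_\ell=\kappa_\ell+O(1/\ell)$. Hence $\Phi_\ell\ll1$, and the mean value $\beta_\ell$ of $\kappa_\ell\Phi_\ell$ over $t$ satisfies
\begin{equation}\label{beta}
\beta_\ell=1+O(1/\ell).
\end{equation}

\begin{lm}\label{test}
The kernel $\Phi$ has the following properties.
\begin{enumerate}
\item For each $(m,m')$, we have $\sum_{t\in\cT}\Phi^2\ll X\Lambda$.
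\item For each unit vector $v\in\C^\cM$, we have $\sum_{m',t}\big|\sum_m\overline{v_m}\,\Phi(m,m',t)\big|^2\ll M^2X/\Lambda$.
\item We have $\|[\Phi]\|_4^4\ll p^{1+\eps}M^4X^2$.
\end{enumerate}
\end{lm}

\begin{pf}
For $\psi\in\Psi$, the characters $\psi$ and $\overline\psi^2$ are primitive, and the map $\psi\mapsto\overline\psi^2$ is two-to-one. Since $\Lambda^2\leq M\leq X$, the large sieve gives
\begin{equation}\label{lst}
\sum_{t\in\cT}\Big|\sum_{\psi\in\Psi}b_\psi\overline\psi(t)^2\Big|^2\ll X\sum_{\psi\in\Psi}|b_\psi|^2
\end{equation}
for all complex numbers $b_\psi$. It also shows that the matrices $P=(\psi(m))_{\psi\in\Psi,\,m\in\cM}$ and $P'=(\psi(m'))_{\psi\in\Psi,\,m'\in\cM'}$ have operator norms $\ll\sqrt M$. Note that $|j_\psi|^2\ll1/\Lambda$ and $\#\Psi\ll\Lambda^2$.

The first assertion is \eqref{lst} with $b_\psi=j_\psi\psi(4N)$.

For the second one, fix $m'$ and take $b_\psi=j_\psi\psi(4pm')(P\overline v)_\psi$. Then $\sum|b_\psi|^2\ll M/\Lambda$, and it remains to sum \eqref{lst} over $m'$.

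For the third one, let $\chi$ be a character of $U$, viewed as an even Dirichlet character modulo $p$. The corresponding block of $[\Phi]$ is ${}^tP\,D_\chi P'$, where $D_\chi$ is the diagonal matrix with entries
\[j_\psi\,\psi(4p)\sum_{t\in\cT}\chi\overline\psi^2(t),\qquad\psi\in\Psi.\]
Its singular values are $\ll Ms_j(D_\chi)$. For $\psi\in\Psi_\ell$, the character $\chi\overline\psi^2$ modulo $p\ell$ is non-principal, and each character arises from at most two pairs $(\chi,\psi)$. The fourth moment bound of Proposition \ref{tools} now gives
\[\|[\Phi]\|_4^4\ll M^4\sum_\chi\|D_\chi\|_4^4\ll\frac{M^4}{\Lambda^2}\sum_{\ell\in\cL}(p\ell)^{1+\eps}X^2\ll p^{1+\eps}M^4X^2.\qedhere\]
\end{pf}

\subsection{Correlation with the class numbers}

\begin{lm}\label{corr}
For each $(m,m')\in\cM\times\cM'$, we have $\displaystyle\sum_{t\in\cT}(h-A_Y)\Phi\gg X^2/\log p$.
\end{lm}

\begin{pf}
We write $h-A_Y=(h-F_Z)+F_Z-A_Y$. By the Cauchy--Schwarz inequality, Proposition \ref{trunc} and Lemma \ref{test},
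\[\sum_t(h-F_Z)\Phi\ll p^\eps(X^3/Z)^{1/2}(X\Lambda)^{1/2}=p^{\eps-\eta/2}X^2.\]

To treat the other two terms, let $c\leq Z$ and $\ell\in\cL$. The function $t\mapsto\kappa_c\Phi_\ell/c$ is $O(1)$ and has period $c\ell$. Let $\beta(c,\ell)$ be its mean value. If $W$ is one of the monotone weights $w$ and $w_c$, partial summation gives
\[\sum_{t\in\cT}W\,\frac{\kappa_c}c\,\Phi_\ell=\beta(c,\ell)\sum_{t\in\cT}W+O(Xc\ell).\]
Summed over $c$ and $\ell$, the error terms contribute $\ll XZ^2\Lambda^2\leq XM^2\leq X^{3/2}$.

If $\ell\nmid c$, then $\beta(c,\ell)=0$ by the Chinese remainder theorem, because $\Phi_\ell$ has mean value zero. This covers all $c\leq Y$, so that $\sum_tA_Y\Phi\ll X^{3/2}$.

If $c=\ell d$, then $d<p^\eta$ is prime to $\ell N$, and Lemma \ref{kappa} gives $\beta(c,\ell)=\beta_\ell\,\mu(d)/(\ell d^2)$. Therefore
\[\sum_tF_Z\Phi=\Big(\sum_tw\Big)\sum_{\ell\in\cL}\frac{\beta_\ell}\ell\sum_{d\leq Z/\ell}\frac{\mu(d)}{d^2}+O(X^{3/2}).\]
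The sum over $d$ contains the term $d=1$, so it is at least $2-\zeta(2)>1/3$. Moreover $\sum_tw\gg X^2$ by \eqref{sizes}, and $\sum_{\ell\in\cL}1/\ell\gg1/\log p$. In view of \eqref{beta}, the main term is $\gg X^2/\log p$, and it dominates all the errors.
\end{pf}

\begin{prop}\label{rank}
The rank $R$ of $[h]$ satisfies $R\gg p^{1-5\eta}M$.
\end{prop}

\begin{pf}
Let $\Pi$ be the orthogonal projection of $\C^{\cM\times U}$ onto $\cV_Y\otimes\C^U$, and put $E=[h-A_Y]$. By Proposition \ref{lowrank}, the matrix
\[B:=(1-\Pi)[h]=(1-\Pi)E\]
satisfies
\begin{equation}\label{Bnorm}
\rk B\leq R,\qquad\|B\|_2^2\leq\|E\|_2^2\ll p^{1+\eps}M^2X^3/Y.
\end{equation}
We have $\langle B,[\Phi]\rangle=\langle E,[\Phi]\rangle-\langle E,\Pi[\Phi]\rangle$. There are $\gg M^2/(\log p)^2$ pairs $(m,m')$, so \eqref{inner} and Lemma \ref{corr} give
\[\langle E,[\Phi]\rangle\gg\frac{pM^2X^2}{(\log p)^3}.\]
Let $v$ run through an orthonormal basis of $\cV_Y$. By the second part of Lemma \ref{test},
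\[\|\Pi[\Phi]\|_2^2=\gamma\sum_v\sum_{m',t}\Big|\sum_m\overline{v_m}\,\Phi(m,m',t)\Big|^2\ll\frac{pY^2M^2X}\Lambda.\]
Together with \eqref{Bnorm}, this yields
\[|\langle E,\Pi[\Phi]\rangle|\ll p^{1+\eps}M^2X^2(Y/\Lambda)^{1/2}=p^{1+\eps-\eta/2}M^2X^2.\]
Hence $|\langle B,[\Phi]\rangle|\gg p^{1-\eps}M^2X^2$.

On the other hand, von Neumann's trace inequality and H\"older's inequality give
\[|\langle B,[\Phi]\rangle|\leq\sum_{j\leq R}s_j(B)\,s_j([\Phi])\leq R^{1/4}\,\|B\|_2\,\|[\Phi]\|_4.\]
By \eqref{Bnorm} and the third part of Lemma \ref{test}, we conclude that
\[R\gg p^{-\eps}\,\frac{(pM^2X^2)^4}{(pM^2X^3/Y)^2\cdot pM^4X^2}=p^{1-\eps}Y^2=p^{1-4\eta-\eps}M.\]
Taking $\eps=\eta$ finishes the proof.
\end{pf}

\section{Proof of the main result}\label{sec_main}

\begin{thm}\label{main}
Let $\eps>0$. For every sufficiently large prime $p$, we have
\begin{equation}\label{maineq}
\Ord(p)\geq\sum_{\substack{4\leq k\leq p+1\\k\text{ even}}}\min\big(\Ord(p,k),p^{1/7}\big)\geq p^{8/7-\eps},
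\end{equation}
and at least $p^{1-\eps}$ of these weights satisfy $\Ord(p,k)\geq p^{1/7-\eps}$.
\end{thm}

\begin{pf}
We approximate $[h]$ once more, by a matrix whose rank is negligible compared with $R=\rk[h]$. Put
\[Y_0=p^{-3\eta}\sqrt M\geq1,\qquad R_0=\rk[A_{Y_0}],\qquad E_0=[h-A_{Y_0}].\]
Proposition \ref{lowrank} gives $R_0\ll p^{1-6\eta}M$, so that $R_0\ll p^{-\eta}R$ by Proposition \ref{rank}. The same two propositions give
\[\frac{\|E_0\|_2^2}{R-R_0}\ll\frac{p^{1+\eps}M^2X^3/Y_0}{p^{1-5\eta}M}\ll p^{3/2+8\eta+\eps}M^{7/2}=p^{2-5\eta/2+\eps},\]
where in this line $\eps$ is arbitrarily small. For large $p$, we thus have $\|6E_0\|_2^2\leq(R-R_0)\,p^{2-2\eta}$.

Since $[6h]-6E_0$ has rank $R_0$, Weyl's inequality gives $s_{R_0+j}([6h])\leq s_j(6E_0)$ for all $j\geq1$. By the inequality between arithmetic and geometric means,
\[\prod_{j=R_0+1}^Rs_j([6h])\leq\left(\frac{\|6E_0\|_2^2}{R-R_0}\right)^{(R-R_0)/2}\leq p^{(1-\eta)R}.\]
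For the first $R_0$ singular values, the trivial bound $H(D)\ll D$ suffices. It gives $\|[6h]\|_2^2\ll pM^2X^5\ll p^{9/2}$, and hence $s_1([6h])\leq p^3$.

Lemma \ref{minor} now shows that $R-R_p\leq3R_0+(1-\eta)R$. Therefore
\[R_p\geq\eta R-3R_0\gg p^{1-5\eta}M=p^{8/7-8\eta}.\]
As $8\eta<1/7$, the term $\gamma$ in Proposition \ref{modp} is negligible. Choosing $\eta<\min(\eps/8,1/100)$ proves \eqref{maineq}.

Finally, apply \eqref{maineq} with $\eps/2$ in place of $\eps$. The weights with $\Ord(p,k)<p^{1/7-\eps}$ contribute at most $p^{8/7-\eps}$ to the sum, and every other weight contributes at most $p^{1/7}$. There are thus at least $p^{1-\eps/2}-p^{1-\eps}\geq p^{1-\eps}$ other weights.
\end{pf}

\begin{Rk}\label{limit}
Up to small powers of $p$, the proof bounds the geometric mean of the singular values of $[h]$ by $p^{3/4}M^{7/4}$. This has to be less than $p$, which explains the choice of $M$ close to $p^{1/7}$. The test kernel $\Phi$ exhibits singular values of this size, up to the same small powers. A larger exponent should therefore require a different matrix.
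\end{Rk}

\section{Applications}\label{sec_app}

\subsection{Hida families and Igusa curves}

Let $\mathrm{Ig}(p)$ be the Igusa curve of level $p$, that is the smooth projective curve over $\F_p$ that covers the $j$-line with group $\F_p^\times/\{\pm1\}$ and classifies generators of the kernel of the Verschiebung.

\begin{cor}\label{hida}
Let $\eps>0$ and let $p$ be sufficiently large. There are at least $p^{8/7-\eps}$ pairwise non-congruent cuspidal Hida families of tame level one, and the $p$-rank of $\mathrm{Ig}(p)$ is at least $p^{8/7-\eps}$.
\end{cor}

\begin{pf}
The ordinary $p$-stabilisation of an ordinary eigenform of level one belongs to a Hida family of tame level one \cite{Hida}, and all the members of a family have the same residual eigensystem. A residual eigensystem determines the weight modulo $p-1$, through the determinant of its Galois representation. The eigensystems counted by $\Ord(p)$ are thus all distinct, and the first assertion follows from Theorem \ref{main}.

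By a theorem of Serre (see \cite[\S12.8]{KM} and \cite[\S5]{Gross}), the map $f\mapsto f(q)\,dq/q$ embeds the direct sum of the spaces of cusp forms modulo $p$ of level one and weights $4\leq k\leq p-1$ into the space of regular differentials on $\mathrm{Ig}(p)$. On forms defined over $\F_p$, the Cartier operator corresponds to $T_p$. The $p$-rank is the dimension of the largest subspace on which the Cartier operator is bijective. It is therefore at least $\Ord(p)-\Ord(p,p+1)=\Ord(p)-O(p)$.
\end{pf}

\subsection{Ordinary Galois representations with large image}

The exclusion of small images below follows Swinnerton-Dyer \cite{SD}.

\begin{cor}\label{galois}
Let $\eps>0$ and let $p$ be sufficiently large. There are at least $p^{15/7-\eps}$ isomorphism classes of continuous odd representations $G_\Q\to\GL_2(\overline\F_p)$ that are unramified outside $p$, are reducible on a decomposition group at $p$, and whose image contains a conjugate of $\SL_2(\F_p)$.
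\end{cor}

\begin{pf}
Let $\overline\chi_p$ be the cyclotomic character modulo $p$. Each eigensystem counted by $\Ord(p,k)$ gives an odd semi-simple representation $\overline\rho$, unramified outside $p$. By a theorem of Deligne \cite[Theorem 2.5]{Edixhoven}, it is reducible on a decomposition group at $p$, with inertial characters $\overline\chi_p^{\,k-1}$ and $1$.

We discard the $O(1)$ weights for which $\overline\chi_p^{\,k-1}$ has order at most $5$. We also discard the reducible representations, of which there is at most one in each weight, namely $1\oplus\overline\chi_p^{\,k-1}$. This removes $O(p)$ eigensystems.

For the remaining ones, the projective image of inertia at $p$ contains an element of order greater than $5$. The projective image of $\overline\rho$ is thus not $\mathfrak A_4$, $\mathfrak S_4$ or $\mathfrak A_5$. If it were dihedral of order prime to $p$, the image of inertia would be cyclic of order greater than $2$, and so would lie in the cyclic subgroup of index two. This subgroup would cut out a quadratic field unramified at every finite place, which is impossible. By Dickson's classification \cite[II.8.27]{Huppert}, the projective image is conjugate to $\mathrm{PSL}_2(\F)$ or $\mathrm{PGL}_2(\F)$ for a finite field $\F$ of characteristic $p$. The commutator subgroup of the image is then conjugate to $\SL_2(\F)$.

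All the twists $\overline\rho\otimes\overline\chi_p^{\,i}$, for $0\leq i<p-1$, have the required properties. A given representation arises from at most two pairs $(\overline\rho,i)$, because $\overline\chi_p^{\,i}$ must be one of its two inertial characters. We obtain at least $\frac{p-1}2(\Ord(p)-O(p))$ isomorphism classes, and Theorem \ref{main} concludes the proof.
\end{pf}

\end{document}
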